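\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\ii}{\mathrm i}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\area}{area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Exponential chromatic numbers of arc and curve complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study colorings of arc and curve complexes, and simplicial maps between the complexes of different surfaces. We prove that the chromatic number of the curve complex of a closed surface of genus $g$ is $2^{\Theta(g)}$, and that the same holds for arc complexes up to a polynomial factor in the size of the surface. The previous lower bound had order $g\log g$. As an application, a simplicial embedding between two such complexes retains a definite fraction of the genus unless the target is exponentially large, and an exponential threshold is best possible. We also obtain the growth of the chromatic number for cluster complexes, free splitting complexes and disk complexes.
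\end{abstract}

\section{Introduction}

The \emph{curve complex} and the \emph{arc complex} of a surface record which simple curves, or which simple arcs between marked points, can be drawn disjointly. They entered the study of mapping class groups with Harvey \cite{Harvey} and Harer \cite{Harer}, and arc complexes reappear as cluster complexes in the work of Fomin--Shapiro--Thurston \cite{FST}. Both are very rigid. Outside a few small cases their isomorphisms are induced by homeomorphisms: this goes back to Ivanov \cite{Iv} for curves, and is due to Irmak--McCarthy \cite{IM} and Disarlo \cite{Dis} for arcs. There are similar results for simplicial embeddings whose target has dimension at most that of the source \cite{Shack,HH,Shin}. Embeddings into larger complexes are the subject of a superrigidity question of Aramayona--Souto \cite{AS}. They were classified for flip graphs by Aramayona--Koberda--Parlier \cite{AKP}, but for arc and curve complexes much less is known.

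\medskip

This paper is about maps into larger complexes. We work with marked surfaces $(S,P)$, which may be closed, punctured or ciliated, and we write $A(S,P)$ and $C(S,P)$ for the two complexes. The \emph{size} $N$ of $(S,P)$ is the number of ideal triangles needed to build it. The most basic target is a simplex. A map to a simplex that collapses no edge is a \emph{coloring}, that is, a partition of the curves or arcs into pairwise crossing families, and the least number of colors is the \emph{chromatic number} $\chi$. Colorings are also an obstacle to superrigidity. A coloring with $k$ colors gives embeddings into complexes of planar surfaces of size $O(k)$, and these embeddings can be chosen arbitrarily on each color class.

\medskip

Our first question is therefore how many colors are needed. Bestvina--Bromberg--Fujiwara \cite{BBF} proved that the curve complex has finite chromatic number, on their way to the finiteness of the asymptotic dimension of mapping class groups. Kim--Koberda \cite{KK} used this number to obstruct embeddings of right-angled Artin groups. The best estimates we know of are those of Gaster--Greene--Vlamis \cite{GGV}. For the closed surface $S_g$ they read
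\begin{equation}\label{eq:GGV}
g\log g\ \lesssim\ \chi(C(S_g))\ \le\ g\,4^g ,
\end{equation}
and they leave open whether the growth is almost linear, exponential, or in between. We show that it is exponential.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. Let $K$ be the curve complex or the arc complex of a marked surface of genus $g\ge2$. Then $K$ has a finite non-empty set $X$ of vertices in which every pairwise crossing subset has at most $2^{-cg}|X|$ elements. In particular
\[
\chi(K)\ge 2^{cg}\qquad\text{and}\qquad \chi(C(S_g))=2^{\Theta(g)} .
\]
The elements of $X$ are curves or loops with distinct non-zero classes in $H_1(S_g;\Z/2)$.
\end{theorem}

For comparison, a simplex of $C(S_g)$ has at most $3g-3$ vertices, and by \cite{GGV} the curves in any one homology class can be colored with $O(g\log g)$ colors. Our set $X$ consists of curves that pass through a chain of subsurfaces of bounded genus, making one choice in each. Two such curves are disjoint when they can stay on a consistent side of each other wherever they run together. This condition has a memory with two states, and we encode it by $2\times2$ matrices of trigonometric polynomials. The main step is a doubling procedure which squares the error in a positivity property of these matrices. The constant $c$ that we obtain is explicit but extremely small, and we do not determine the base of the exponential.

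\medskip

Our second question concerns the genus. An isomorphism between arc complexes preserves it \cite{Dis}. Does a simplicial embedding still detect it? It does, up to a constant factor, throughout an exponential range.

\begin{theorem}\label{thm:maps}
Let $K$ be the arc or curve complex of a marked surface of genus $g\ge2$ and size $N$.
\begin{enumerate}
\item Let $K'$ be the arc or curve complex of a marked surface of genus $g'$ and size $N'$. If there is a simplicial embedding $K\to K'$, or merely an edge-preserving map, then
\[
2g'+3\log_2N'+4\ \ge\ cg .
\]
\item The complex $K$ embeds in the arc complex of a surface of genus $0$, and in the curve complex of a surface of genus $0$, both of size at most $6\cdot4^{g+2}N^3$.
\end{enumerate}
\end{theorem}

For instance, if $N'\le2^{cg/6}$ then $g'\ge cg/4-2$, and the smallest planar surface whose curve complex contains $C(S_g)$ has size $2^{\Theta(g)}$. Part (2) is an elementary use of colorings, included to show that the range in part (1) has the right order. Both parts use an upper bound on $\chi$ which is exponential in the genus but polynomial in the size. We obtain it by adapting ideas of \cite{GGV}.

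\medskip

Theorem \ref{thm:main} also applies to complexes that contain arc complexes. The first application is to cluster algebras.

\begin{corollary}\label{cor:cluster}
The largest chromatic number of the cluster complex of a skew-symmetric cluster algebra of rank $n$ is $2^{\Theta(n)}$. Exponential growth already occurs for ciliated surfaces without punctures.
\end{corollary}

The second is to free groups and handlebodies. For the free splitting complex, also called the sphere complex, a lower bound of order $n\log n$ and a doubly exponential upper bound were given in \cite{BHOS}. We improve both.

\begin{corollary}\label{cor:free}
The free splitting complex of the free group of rank $n$ and the disk complex of the handlebody of genus $n$ have chromatic number $2^{\Theta(n)}$.
\end{corollary}

Section \ref{sec:setup} fixes the notation and derives the two corollaries from Theorem \ref{thm:main}. Section \ref{sec:lower} constructs the set $X$, establishes the positivity lemmas and proves Theorem \ref{thm:main}. Section \ref{sec:upper} constructs a coloring and proves Theorem \ref{thm:maps}.

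\section{Combinatorics of arc and curve complexes}\label{sec:setup}

\subsection{Topological set-up}

A \emph{marked surface} $(S,P)$ consists of a compact connected oriented surface $S$ and a finite set $P\subset S$ that meets every boundary component. If $S$ is closed, $P$ may be empty. Interior points of $P$ are called \emph{punctures}. If $S$ has genus $g$, with $b$ boundary components, $s$ punctures and $p$ marked points on the boundary, its \emph{size} is
\[
N=4g-4+2b+2s+p .
\]
We always assume $N\ge1$, which gives $|P|\le N+2$. Capping each boundary component with a disk produces the closed surface $S_g$, and all homology classes are taken in $S_g$.

An \emph{arc} is a path with endpoints in $P$ whose interior is embedded in $S\setminus(P\cup\partial S)$, and which does not cut off an unpunctured monogon or bigon. It is a \emph{loop} if its endpoints agree. A \emph{curve} is a simple closed curve in $S\setminus(P\cup\partial S)$ which is not parallel to a boundary component and does not bound a disk with at most one puncture. Both are taken up to isotopy relative to $P$. Two distinct classes are \emph{disjoint} if they have representatives with disjoint interiors, and they \emph{cross} otherwise.

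We will use the following standard facts of hyperbolic geometry.

\begin{lemma}\label{lem:hyp}
The surface $S\setminus P$ has a complete hyperbolic metric with geodesic boundary and area $\pi N$. For this metric the following holds:
\begin{enumerate}
\item every arc or curve has a unique geodesic representative, and disjoint classes have disjoint geodesic representatives;
\item every piece obtained by cutting along finitely many disjoint geodesic arcs or curves has area a positive multiple of $\pi$, and contains an embedded disk of radius $1/2$.
\end{enumerate}
\end{lemma}

For (2), recall that each piece can be cut into ideal triangles, which may spiral around closed geodesics. An ideal triangle has area $\pi$ and inradius $\frac12\log3>\frac12$.

\subsection{The complexes and their colorings}

\begin{definition}
The curve complex $C(S,P)$ has one simplex for each finite non-empty set of pairwise disjoint curves. When $P\neq\varnothing$, the arc complex $A(S,P)$ is defined in the same way using arcs.
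\end{definition}

\begin{definition}
A map between the vertex sets of two complexes is \emph{edge-preserving} if it sends the two ends of every edge to the two ends of an edge. A \emph{coloring} of $K$ with $k$ colors is an edge-preserving map from $K$ to a simplex with $k$ vertices. The least such $k$ is denoted by $\chi(K)$.
\end{definition}

Every simplicial embedding is edge-preserving. Composing maps gives the following.

\begin{lemma}\label{lem:mono}
If there is an edge-preserving map $K\to K'$, then $\chi(K)\le\chi(K')$.
\end{lemma}

\subsection{Cluster complexes}

The cluster complex of a cluster algebra has the cluster variables as vertices and the clusters as maximal simplices. We need two known results. First, the cluster complex attached to a marked surface with non-empty boundary and no punctures is its arc complex, and the rank is $6g+3b+p-6$ \cite{FST}. Second, in a skew-symmetric cluster algebra of rank $n$ with a chosen initial seed, every cluster variable has a $\mathbf g$-vector in $\Z^n$, and the $\mathbf g$-vectors of any cluster form a basis of $\Z^n$ \cite{DWZ}.

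\begin{proof}[Proof of Corollary \ref{cor:cluster}]
The vectors of a basis of $\Z^n$ are distinct modulo $2$. Reducing $\mathbf g$-vectors modulo $2$ therefore gives a coloring with at most $2^n$ colors. Conversely, let $n\ge10$ and $g=\lfloor(n+2)/6\rfloor$. The surface of genus $g$ with one boundary component carrying $n+3-6g$ marked points has rank $n$. By Theorem \ref{thm:main} its cluster complex needs at least $2^{cg}$ colors.
\end{proof}

\subsection{Free splittings and disks}

The vertices of the free splitting complex of $\F_n$ are the non-trivial splittings of $\F_n$ as a graph of groups with one edge and trivial edge group, up to equivalence. Two of them are adjacent if they are the two collapses of a splitting with two edges. The disk complex of a handlebody is the subcomplex of the curve complex of its boundary spanned by the curves that bound disks.

\begin{proof}[Proof of Corollary \ref{cor:free}]
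Let $n\ge4$. The closed surface of genus $g=\lfloor n/2\rfloor$ with $n-2g+1$ open disks removed has fundamental group $\F_n$, and its product with an interval is a handlebody of genus $n$. Regard the removed disks as punctures. Each arc $a$ in the set $X$ of Theorem \ref{thm:main} gives a dual free splitting and a disk $a\times[0,1]$. Each of these determines the homomorphism $\F_n\to\Z/2$ given by intersection with $a$. These homomorphisms are distinct and non-zero, so the splittings and disks are distinct and non-trivial. Disjoint arcs give adjacent vertices. Hence both chromatic numbers are at least $2^{cg}$.

The upper bound for the disk complex follows from \eqref{eq:GGV}. We now color the free splitting complex with at most $n2^{n+1}$ colors, using separate colors for separating and non-separating splittings.

For a separating splitting, choose a vertex group $V$ of rank at most $n/2$. The color consists of the rank of $V$ and a non-zero vector of $H_1(V;\Z/2)\subset H_1(\F_n;\Z/2)$. Two adjacent separating splittings have the form $G_1*(G_2*G_3)$ and $(G_1*G_2)*G_3$, with all $G_j$ non-trivial. The chosen groups cannot be $G_2*G_3$ and $G_1*G_2$, because their ranks add up to more than $n$. If they are $G_1$ and $G_3$, the chosen vectors differ. In the two remaining cases the ranks differ.

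A non-separating splitting determines an epimorphism $\varphi:\F_n\to\Z$ up to sign. Fix one sign for each pair $\pm\varphi$. The group $H_1(\ker\varphi;\Z)$ is a free $\Z[t^{\pm1}]$-module of rank $n-1$, and we fix a generator $\omega_\varphi$ of its top exterior power. A basis of the vertex group $V$ is a basis of this module, so its exterior product equals $\pm t^k\omega_\varphi$ for some $k$. Changing the basis of $V$ affects only the sign, and conjugating $V$ changes $k$ by a multiple of $n-1$. The color consists of $\varphi$ modulo $2$ and $k$ modulo $n-1$.

The common refinement of two adjacent non-separating splittings is a rose with two petals or a circle with two vertices. In the first case the two epimorphisms differ modulo $2$. In the second case they agree, and $\F_n=G_1*G_2*\langle w\rangle$ with $G_1,G_2$ non-trivial and $\varphi(w)=\pm1$. The vertex groups of the two splittings are $G_1*G_2$ and $G_1*wG_2w^{-1}$. Up to sign, the two values of $k$ differ by the rank of $G_2$, which lies between $1$ and $n-2$.
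\end{proof}

\section{Proof of Theorem 1.1}\label{sec:lower}

In Subsection \ref{sub:graph} we define a finite graph $\Gamma_m$ and draw it on a surface of genus $O(m)$. In Subsection \ref{sub:pos} we construct an almost non-negative trigonometric polynomial whose frequencies are differences of adjacent vertices. In Subsection \ref{sub:count} we use it to bound the independent sets of $\Gamma_m$.

Throughout this section $q$ is a fixed integer such that
\[
H:=1+\frac12+\dots+\frac1q\ \ge\ 4320 .
\]

\subsection{The graph $\Gamma_m$}\label{sub:graph}

\begin{definition}
A \emph{step} is a pair $(d,d')$ of non-zero integers with $|d|,|d'|\le q$. Its \emph{entry sign} is $\sgn d$ and its \emph{exit sign} is $\sgn d'$. A non-zero vector $\delta=(\delta_1,\dots,\delta_m)\in(\Z^2)^m$ is \emph{coherent} if
\begin{itemize}
\item every non-zero $\delta_j$ is a step;
\item the exit sign of each non-zero $\delta_j$ equals the entry sign of the next non-zero one, if there is one.
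\end{itemize}
The \emph{type} of $\delta$ is the pair $(\sigma,\tau)$ formed by the entry sign of its first step and the exit sign of its last step. A coherent vector is \emph{closed} if $\sigma=\tau$.
\end{definition}

If $\delta$ is closed then so is $-\delta$, so the following relation is symmetric.

\begin{definition}
The graph $\Gamma_m$ has vertex set $X_m=(\{1,\dots,3q\}^2)^m$. Two vertices $x,y$ are adjacent if $y-x$ is a closed coherent vector.
\end{definition}

\begin{lemma}[Realization]\label{lem:real}
Let $K$ be the curve or arc complex of a marked surface of genus $g\ge9q^2m$. There is an edge-preserving map $\Gamma_m\to K$ that sends the vertices to curves or loops with distinct non-zero classes in $H_1(S_g;\Z/2)$.
\end{lemma}

\begin{proof}
Take $m$ squares $V_j$, indexed by $j\in\Z/m$. For every $j$ and every $(u,v)\in\{1,\dots,3q\}^2$ take a rectangular band $B_j(u,v)$. Glue its left side to an interval in the right side of $V_j$, and its right side to an interval in the left side of $V_{j+1}$. Both gluings preserve the upward direction. Choose the intervals pairwise disjoint and so that
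\begin{itemize}
\item on the right side of $V_j$, a band with larger $u$ is attached higher;
\item on the left side of $V_{j+1}$, a band with larger $v$ is attached higher.
\end{itemize}
Ties are broken arbitrarily. The result is a connected oriented surface $F$. It retracts onto a graph with $m$ vertices and $9q^2m$ edges.

The double of $F$ is a closed surface of genus $9q^2m-m+1\le g$, and it retracts onto $F$. Adding handles to the second half of the double, we obtain an embedding $F\subset S_g$ which is injective on homology modulo $2$. We recover $(S,P)$ by placing the boundary components and the marked points outside $F$.

For $x=(x_1,\dots,x_m)\in X_m$, let $\gamma_x$ be the simple closed curve that runs horizontally through each band $B_j(x_j)$ and crosses each square along a straight segment. Its isotopy class does not depend on the heights chosen inside the bands. Different $x$ give different cycles of the graph, so the homology classes of the $\gamma_x$ modulo $2$ are distinct and non-zero. In particular the $\gamma_x$ are distinct vertices of $C(S,P)$.

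Suppose that $\delta=y-x$ is closed. For each $j$, let $\sigma_j$ be the exit sign of the first non-zero term of the cyclic sequence $\delta_{j-1},\delta_{j-2},\dots$. If $\delta_j=0$, the two curves share the band $B_j(x_j)$. In that band we draw $\gamma_y$ above $\gamma_x$ if $\sigma_j=+1$, and below it otherwise.

On the left side of $V_j$, the curve $\gamma_y$ is now above $\gamma_x$ exactly when $\sigma_j=+1$. Indeed, if $\delta_{j-1}\ne0$ this follows from the order of the bands, and if $\delta_{j-1}=0$ then $\sigma_j=\sigma_{j-1}$. The same holds on the right side of $V_j$: if $\delta_j=0$ it holds by our choice, and if $\delta_j\ne0$ its entry sign is $\sigma_j$, because $\delta$ is closed. So the two segments in $V_j$ are in the same vertical order at both ends, and they do not meet. Hence $\gamma_x$ and $\gamma_y$ are disjoint.

For the arc complex, place one marked point $z$ at the center of $V_1$. If $z$ is to lie on the boundary, let its boundary component enclose a small disk that touches $z$ and otherwise lies above both diagonals of $V_1$. Replace the segment $\gamma_x\cap V_1$ by the two segments joining its ends to $z$. This gives a loop based at $z$ in the homology class of $\gamma_x$. For adjacent $x,y$ the two loops meet only at $z$.
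\end{proof}

\subsection{The positivity lemmas}\label{sub:pos}

Our aim here is the following statement.

\begin{proposition}\label{prop:poly}
Let $m$ be a power of $2$. There is a real-valued trigonometric polynomial
\[
f(\theta)=\sum_{\delta\ \mathrm{closed}}c_\delta\,e^{\ii\langle\delta,\theta\rangle},\qquad\theta\in\R^{2m},
\]
such that $f(0)\ge1$ and $f(\theta)\ge-4^{-m}$ for every $\theta$.
\end{proposition}

Note that $f$ has no constant term, since coherent vectors are non-zero. We will obtain $f$ as the trace of a matrix that keeps track of entry and exit signs.

\subsubsection{Admissible matrices}

For $\sigma,\tau\in\{\pm1\}$ set
\[
\mathsf e_{\sigma\tau}=\frac12\begin{pmatrix}1\\ \ii\sigma\end{pmatrix}\begin{pmatrix}1&-\ii\tau\end{pmatrix}.
\]
A direct computation gives
\begin{equation}\label{eq:units}
\mathsf e_{\sigma\tau}\,\mathsf e_{\sigma'\tau'}=\frac{1+\tau\sigma'}2\,\mathsf e_{\sigma\tau'},\qquad \tr\mathsf e_{\sigma\tau}=\frac{1+\sigma\tau}2 .
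\end{equation}
If $\delta$ is coherent of type $(\sigma,\tau)$, we write $\mathsf e(\delta)=\mathsf e_{\sigma\tau}$.

\begin{definition}
A function $U$ from $\R^{2m}$ to the real $2\times2$ matrices is \emph{admissible} if there are real numbers $c_\delta$ such that
\[
U(\theta)=\sum_{\delta\ \mathrm{coherent}}c_\delta\,e^{\ii\langle\delta,\theta\rangle}\,\mathsf e(\delta).
\]
\end{definition}

\begin{lemma}\label{lem:adm}
Let $U$ be admissible on $\R^{2m}$. The following holds:
\begin{enumerate}
\item all the frequencies of $\tr U$ are closed coherent vectors;
\item for every $t\in\R$, the function $(\theta,\theta')\mapsto U(\theta)U(\theta')+t\,U(\theta)+t\,U(\theta')$ is admissible on $\R^{4m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from the trace formula in \eqref{eq:units}. For (2), let $\delta,\delta'$ be coherent. By \eqref{eq:units}, the product $\mathsf e(\delta)\mathsf e(\delta')$ vanishes unless the last exit sign of $\delta$ equals the first entry sign of $\delta'$. In that case the concatenation $(\delta,\delta')$ is coherent, and the product is $\mathsf e(\delta,\delta')$. The vectors $(\delta,0)$ and $(0,\delta)$ are coherent and have the type of $\delta$. So each of the three terms is admissible.
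\end{proof}

\subsubsection{Cones of positive matrices}

We write $\|E\|$ for the largest absolute value of an entry of a real $2\times2$ matrix $E$. Thus $\|EE'\|\le2\|E\|\,\|E'\|$.

\begin{definition}
For $1\le r\le2$, let $\Pi_r$ be the set of real $2\times2$ matrices $M$ such that
\[
\begin{pmatrix}1&\alpha\end{pmatrix}M\begin{pmatrix}1\\ \beta\end{pmatrix}\ge0\qquad\text{whenever }|\alpha|,|\beta|\le r .
\]
A matrix is \emph{$(r,\varepsilon)$-positive} if it equals $M+E$ with $M\in\Pi_r$ and $\|E\|\le\varepsilon$.
\end{definition}

The set $\Pi_r$ is a convex cone, and $\Pi_r\subset\Pi_{r'}$ when $r'\le r$.

\begin{lemma}\label{lem:cone}
Let $M,M'\in\Pi_r$. The following holds:
\begin{enumerate}
\item $MM'\in\Pi_r$ and $\tr M\ge0$;
\item if $\|E\|\le\eta$ and $r-9\eta\ge1$, then $M(\Id+E)$ and $(\Id+E)M$ belong to $\Pi_{r-9\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): Let $w_\pm$ be the column vectors $(1,\pm1)^T$, so that $\Id=\frac12(w_+w_+^T+w_-w_-^T)$. Inserting this identity between $M$ and $M'$ writes $(1,\alpha)MM'(1,\beta)^T$ as a sum of products of non-negative numbers. It also gives $\tr M=\frac12(w_+^TMw_++w_-^TMw_-)\ge0$.

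(2): Let $|\beta|\le r-9\eta$. Then $(\Id+E)(1,\beta)^T=(1+e_0,\beta+e_1)^T$ with $|e_0|,|e_1|\le3\eta\le\frac13$. This is a positive multiple of $(1,\beta')^T$, where
\[
|\beta'|\le\frac{r-6\eta}{1-3\eta}\le r
\]
because $r\le2$. This proves the claim for $M(\Id+E)$. The other claim follows by transposition.
\end{proof}

The next lemma essentially squares the error $\varepsilon$, at the price of a small decrease in $r$.

\begin{lemma}[Doubling]\label{lem:double}
Let $W,W'$ be $(r,\varepsilon)$-positive matrices, with $\varepsilon>0$. Let $\eta>0$ satisfy $r-9\eta\ge1$, and put $t=\varepsilon/\eta$. Then $WW'+tW+tW'$ is $(r-9\eta,\,3\varepsilon^2/\eta)$-positive.
\end{lemma}

\begin{proof}
Write $W=M+E$ and $W'=M'+E'$ as in the definition. Then
\[
WW'+tW+tW'=\Bigl[MM'+tM\bigl(\Id+\tfrac1tE'\bigr)+t\bigl(\Id+\tfrac1tE\bigr)M'\Bigr]+\Bigl[EE'+tE+tE'\Bigr].
\]
By Lemma \ref{lem:cone}, each term in the first bracket belongs to $\Pi_{r-9\eta}$. The second bracket has norm at most $2\varepsilon^2+2\varepsilon^2/\eta$. This is at most $3\varepsilon^2/\eta$, since $\eta\le\frac19$.
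\end{proof}

\subsubsection{The initial matrix}

To start the doubling we use a classical property of the sums
\[
\lambda(\theta)=\sum_{d=1}^q\frac{\cos d\theta}d,\qquad\mu(\theta)=\sum_{d=1}^q\frac{\sin d\theta}d .
\]
Both are bounded by $H$ in absolute value, and $\lambda(0)=H$, $\mu(0)=0$.

\begin{lemma}\label{lem:sums}
For every $\theta\in\R$ we have $\lambda(\theta)\ge-\pi$ and $|\mu(\theta)|\le1+\pi$.
\end{lemma}

\begin{proof}
By symmetry we may assume $0<\theta\le\pi$. The terms with $d\le1/\theta$ contribute a non-negative number to $\lambda$, and a number in $[0,1]$ to $\mu$. In the remaining terms the coefficients $1/d$ decrease and are less than $\theta$. The sum of $e^{\ii d\theta}$ over any interval of integers has modulus at most $1/\sin(\theta/2)\le\pi/\theta$. By summation by parts, the remaining terms contribute to $\lambda+\ii\mu$ a number of modulus at most $\pi$.
\end{proof}

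\begin{lemma}\label{lem:base}
There is an admissible function $U_0$ on $\R^2$ such that $U_0(0)=\mathrm{diag}(1,0)$ and all the values of $U_0$ are $(2,\frac1{432})$-positive.
\end{lemma}

\begin{proof}
Set
\[
U_0(\theta_1,\theta_2)=\frac1{2H^2}\sum_{(d,d')\text{ a step}}\frac{e^{\ii(d\theta_1+d'\theta_2)}}{|dd'|}\,\mathsf e_{\sgn d,\,\sgn d'} .
\]
The sums over $d$ and $d'$ separate, and we find
\[
U_0(\theta_1,\theta_2)=\frac1{H^2}\begin{pmatrix}\lambda(\theta_1)\\-\mu(\theta_1)\end{pmatrix}\begin{pmatrix}\lambda(\theta_2)&\mu(\theta_2)\end{pmatrix}.
\]
So $U_0$ is real, hence admissible, and it has the required value at $0$.

Suppose that $\lambda(\theta_1)\ge10$ and $\lambda(\theta_2)\ge10$. Since $|\mu|<5$, for $|\alpha|,|\beta|\le2$ both $\lambda(\theta_1)-\alpha\mu(\theta_1)$ and $\lambda(\theta_2)+\beta\mu(\theta_2)$ are positive. Hence $U_0(\theta_1,\theta_2)\in\Pi_2$.

Otherwise, by Lemma \ref{lem:sums}, one of the two vectors has entries of absolute value at most $10$. The entries of the other have absolute value at most $H$. Hence $\|U_0(\theta_1,\theta_2)\|\le10/H\le\frac1{432}$.
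\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
For $k\ge0$ put
\[
r_k=1+2^{-k},\qquad\eta_k=\frac1{18\cdot2^k},\qquad\varepsilon_k=\frac{4^{-2^k}}{108\cdot2^k},\qquad t_k=\frac{\varepsilon_k}{\eta_k}.
\]
Then $r_0=2$, $\varepsilon_0=\frac1{432}$, $r_{k+1}=r_k-9\eta_k$ and $\varepsilon_{k+1}=3\varepsilon_k^2/\eta_k$. Starting from the function $U_0$ of Lemma \ref{lem:base}, define
\[
U_{k+1}(\theta,\theta')=U_k(\theta)U_k(\theta')+t_kU_k(\theta)+t_kU_k(\theta').
\]
By induction on $k$, the following holds with $m=2^k$:
\begin{itemize}
\item $U_k$ is admissible on $\R^{2m}$, by Lemma \ref{lem:adm};
\item all the values of $U_k$ are $(r_k,\varepsilon_k)$-positive, by Lemma \ref{lem:double};
\item $U_k(0)=\mathrm{diag}(a_k,0)$ with $a_k\ge1$, because $a_{k+1}=a_k^2+2t_ka_k$.
\end{itemize}
Let $f=\tr U_k$. Its frequencies are closed coherent vectors by Lemma \ref{lem:adm}, and $f(0)=a_k\ge1$. By Lemma \ref{lem:cone} we have $f\ge-2\varepsilon_k\ge-4^{-m}$.
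\end{proof}

\subsection{Independent sets and Theorem 1.1}\label{sub:count}

The passage from a positive polynomial to a bound on independent sets is the method of Delsarte \cite{Del} and Kamae--Mend\`es France \cite{KMF}.

\begin{lemma}\label{lem:indep}
Let $m$ be a power of $2$. If $Y\subset X_m$ contains no two adjacent vertices of $\Gamma_m$, then $|Y|\le(4/9)^m|X_m|$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the set of the $(4q)^{2m}$ points of $[0,2\pi)^{2m}$ whose coordinates are multiples of $2\pi/(4q)$. Put $\widehat Y(\theta)=\sum_{x\in Y}e^{\ii\langle x,\theta\rangle}$, and let $f$ be given by Proposition \ref{prop:poly}. By orthogonality of characters,
\[
\frac1{|\Theta|}\sum_{\theta\in\Theta}f(\theta)\,|\widehat Y(\theta)|^2=\sum_{\delta\ \mathrm{closed}}c_\delta\cdot\#\{(x,y)\in Y^2:\ y-x\equiv\delta \bmod 4q\}.
\]
The coordinates of $y-x$ have absolute value less than $3q$, and those of $\delta$ have absolute value at most $q$. The congruence therefore forces $y-x=\delta$, which is impossible in $Y$. So the right-hand side is zero.

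On the left-hand side, the term $\theta=0$ contributes at least $|Y|^2/|\Theta|$. The average of $|\widehat Y|^2$ over $\Theta$ is $|Y|$, so the other terms contribute at least $-4^{-m}|Y|$. It follows that
\[
|Y|\le4^{-m}(4q)^{2m}=(4/9)^m(3q)^{2m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $c=1/(18q^2)$. If $2\le g<9q^2$, let $X$ consist of two disjoint curves, or loops, with independent homology classes modulo $2$. This set works because $2^{-cg}\ge\frac12$.

If $g\ge9q^2$, let $m$ be the largest power of $2$ with $9q^2m\le g$. Then $m>cg$. Let $X$ be the image of $X_m$ under the injective map of Lemma \ref{lem:real}. A pairwise crossing subset of $X$ comes from a subset of $X_m$ with no two adjacent vertices. By Lemma \ref{lem:indep} it has at most $(4/9)^m|X|\le2^{-cg}|X|$ elements.

Every color class of a coloring of $K$ is pairwise crossing, so $\chi(K)\ge2^{cg}$. Together with the upper bound in \eqref{eq:GGV}, or with Proposition \ref{prop:upper} below, this gives $\chi(C(S_g))=2^{\Theta(g)}$.
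\end{proof}

\section{Proof of Theorem 1.2}\label{sec:upper}

We first show that marked points and boundary components cost only a polynomial factor in the chromatic number.

\begin{proposition}\label{prop:upper}
If $K$ is the arc or curve complex of a marked surface of genus $g\ge0$ and size $N$, then $\chi(K)\le4^{g+2}N^3$.
\end{proposition}

The plan is that of \cite{GGV}: sort the vertices by homology class, separate homologous vertices by a cyclic invariant, and color the separating ones by a point that they enclose.

\subsection{Construction of the coloring}

Fix a metric as in Lemma \ref{lem:hyp} and represent the vertices of $K$ by geodesics. We regard hyperbolic area as a measure of total mass $\pi N$ on $S_g$, vanishing on the capping disks. The construction has three steps.

\paragraph{Step 1} Assign a homology class to each vertex.

For each pair of distinct marked points fix an oriented path $\rho$ between them. Orient every arc $a$ with these endpoints like $\rho$, and let $[a]\in H_1(S_g;\Z)$ be the class of $a-\rho$.

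Call a curve or a loop \emph{null} if its class in $H_1(S_g;\Z)$ is zero. Choose one element from each pair $\pm h$ of non-zero classes, and orient every other curve or loop $a$ so that its class $[a]$ is a chosen one. An arc with distinct endpoints is never called null.

\paragraph{Step 2} Color the vertices that are not null.

For each set of endpoints and each class that occur, fix a reference vertex $a_0$. If $a$ has the same endpoints and class as $a_0$, then $a-a_0$ bounds an integral $2$-chain in $S_g$. This chain is unique up to multiples of the fundamental class, so its area is a well-defined element $\area(a)\in\R/\pi N\Z$. Divide this circle into $N$ half-open intervals of length $\pi$. The color of $a$ consists of
\begin{itemize}
\item its set of endpoints, which is empty for a curve;
\item the class $[a]$ modulo $2$;
\item the interval that contains $\area(a)$.
\end{itemize}
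There are at most $(N+2)(N+3)/2\le6N^2$ sets of endpoints, so we use at most $6\cdot4^gN^3$ colors.

Suppose that $a$ and $b$ are distinct and disjoint, with the same endpoints and the same class modulo $2$. Then $a+b$ bounds modulo $2$. So some union $R$ of components of $S_g\setminus(a\cup b)$ lies on exactly one side of $a$ and on exactly one side of $b$, and $\partial R=\pm a\pm b$.

We cannot have $\partial R=\pm(a+b)$. For arcs with distinct endpoints $a+b$ is not a cycle, and for curves or loops it would give $[a]=-[b]$, against our choice of orientations. Hence $[a]=[b]$ and $\area(a)-\area(b)=\pm\area(R)$. By Lemma \ref{lem:hyp}, both $R$ and its complement have area at least $\pi$. So $\area(a)$ and $\area(b)$ lie in different intervals.

\paragraph{Step 3} Color the null vertices with new colors.

Among the centers of embedded hyperbolic disks of radius $1/2$, choose a maximal set $Z$ of points at pairwise distance at least $1/2$. The open disks of radius $1/4$ around these points are disjoint and have area greater than $\pi/16$, so $|Z|\le16N$. By maximality, every embedded open disk of radius $1/2$ contains a point of $Z$.

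A null vertex $a$ separates $S_g$ into two open sides $R_a$ and $R_a'$, which we name so that $\area(R_a)\le\pi N/2$. By Lemma \ref{lem:hyp}, the area of $R_a$ is a positive multiple of $\pi$ and $R_a$ contains a point of $Z$. The color of $a$ consists of this area and one such point. We use at most $8N^2$ colors.

Suppose that two distinct disjoint null vertices $a,b$ have the same color. One side of $a$ misses $b$, so it is contained in one side of $b$. By Lemma \ref{lem:hyp} it has strictly smaller area than that side. Each of the four possibilities is excluded:
\begin{itemize}
\item $R_a\subset R_b$ and $R_a'\subset R_b'$ contradict the equality of the areas;
\item $R_a\subset R_b'$ contradicts the fact that $R_a$ and $R_b$ share a point;
\item $R_a'\subset R_b$ gives $\area(R_b)>\pi N/2$.
\end{itemize}

In total we have used at most $6\cdot4^gN^3+8N^2\le4^{g+2}N^3$ colors. This proves Proposition \ref{prop:upper}. \qed

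\subsection{Simplicial maps and Theorem 1.2}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
(1): By Theorem \ref{thm:main}, Lemma \ref{lem:mono} and Proposition \ref{prop:upper},
\[
2^{cg}\le\chi(K)\le\chi(K')\le4^{g'+2}(N')^3 .
\]
Taking logarithms gives the inequality.

(2): Color $K$ with $k=4^{g+2}N^3$ colors. Suppose that a complex $K'$ of arcs or curves has $k$ infinite sets of vertices $L_1,\dots,L_k$ such that elements of different sets are distinct and disjoint. Choose any injection of the $j$-th color class into $L_j$, for each $j$. The vertices of a simplex of $K$ have different colors, so their images are pairwise disjoint. We obtain a simplicial embedding $K\to K'$. It remains to find such sets on planar surfaces.

For arcs, take a disk with $k$ holes and one marked point on each boundary component. Its size is $3k-1$. Draw $k$ disjoint loops based at the outer marked point, each surrounding one hole. They cut off $k$ annuli. Let $L_j$ be the infinite set of arcs that join the two marked points of the $j$-th annulus inside it.

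For curves, take a sphere with $3k$ punctures, of size $6k-4$, and choose $k$ disjoint disks with three punctures each. Let $L_j$ be the infinite set of curves in the $j$-th disk that surround exactly two of its punctures.
\end{proof}

\end{document}
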